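# The Batchelor scale for the Pierrehumbert flow and other flows with random phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Batchelor scale conjecture predicts that a scalar stirred by a smooth chaotic flow decays at an exponential rate that stays of order one as the diffusivity vanishes. For the Pierrehumbert flow, made of alternating sine shears with fixed amplitude and random phases, the decay is known to be at least this fast. We prove the missing bound, which settles the conjecture for this flow. The bound holds in every dimension, for any sequence of plane waves with bounded amplitudes and wavevectors, provided only that the phases are random. The proof uses two devices: comparison with an approximant in a mixed norm, and subharmonicity.

## 1. Introduction

Let $u(t,x)$ be a divergence-free velocity field on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. Given a diffusivity $\kappa\ge0$, a *passive scalar* is a solution of
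$$\partial_tf+u\cdot\nabla f=\kappa\Delta f. \tag{1.1}$$
We take $f_0$ of mean zero and write $\|\cdot\|$ for the $L^2$ norm with respect to normalized volume. The energy identity reads
$$\frac{d}{dt}\log\|f_t\|=-\kappa\,\frac{\|\nabla f_t\|^2}{\|f_t\|^2}. \tag{1.2}$$
A decay rate of order one therefore means that the scalar lives at the *Batchelor scale* $\sqrt\kappa$ [Ba].

For a stationary random $u$, let $\lambda^\kappa$ be the top Lyapunov exponent of (1.1) on mean-zero data. The *Batchelor scale conjecture* for $u$ (see [Pi, MD, CC]) consists of two assertions:

- (i) $\limsup_{\kappa\to0}\lambda^\kappa<0$;
- (ii) $\liminf_{\kappa\to0}\lambda^\kappa>-\infty$.

The standard test case is the *Pierrehumbert flow* [Pi] on $\mathbb T^2$. Fix $A>0$, let $\theta_0,\theta_1,\dots$ be independent and uniform on $[0,2\pi)$, and for $t\in[n,n+1)$ set
$$u(t,x)=\begin{cases}(A\sin(x_2-\theta_n),\,0),& n\text{ even},\\ (0,\,A\sin(x_1-\theta_n)),& n\text{ odd}.\end{cases}\tag{1.3}$$
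For this flow, (i) is a theorem of Cooperman, Iyer and Son [CIS]. We prove (ii).

**Theorem 1.1.** *Let $A>0$ and $k_0\in\mathbb Z^2\setminus\{0\}$. There are $\gamma,C,\kappa_0>0$ such that, for $0<\kappa\le\kappa_0$ and every mean-zero $f_0\in L^2$ with $\hat f_0(k_0)\neq0$, the solution of (1.1), (1.3) satisfies almost surely*
$$-C\le\lim_{t\to\infty}\frac1t\log\|f_t\|\le\lambda^\kappa\le-\gamma,\qquad \frac\gamma\kappa\le\lim_{T\to\infty}\frac1T\int_0^T\frac{\|\nabla f_t\|^2}{\|f_t\|^2}\,dt\le\frac C\kappa .$$

The lower bound is a special case of Theorem 4.1. Two features of that theorem should be noted.

1. Only the phases are random. There is no averaging over amplitudes, directions or switching times. Amplitudes and directions may even be chosen by an adversary who watches the scalar.
2. The bound comes from an inequality for a single step, valid for all data however rough, with a constant independent of $\kappa$.

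### 1.1 A mixed-norm method for lower bounds

We start without diffusion. For $g\in L^2(\mathbb T)$ with Fourier coefficients $g_j$, consider the weak seminorm $|g|_w=|(g_0,g_1)|$.

**Proposition 1.2.** *For $\beta\in\mathbb R$ and $g\in L^2(\mathbb T)$,*
$$\frac1{2\pi}\int_0^{2\pi}\log\big|e^{-2i\beta\sin(\cdot-\theta)}g\big|_w\,d\theta\ \ge\ \log|g|_w-2|\beta|-\beta^2 .$$

*Proof.* For $|z|\le1$, let $g_j(z)$ be the Fourier coefficients of $\exp(\beta\bar ze^{-iy}-\beta ze^{iy})g(y)$. This function is $g$ at $z=0$, and it is the sheared function at $z=e^{-i\theta}$. Differentiation gives $\bar\partial g_0=\beta g_1$ and $\partial g_1=-\beta g_0$. Hence $\Psi=(g_0,\overline{g_1})$ satisfies $|\bar\partial\Psi|=|\beta||\Psi|$. This makes $\log|\Psi|$ subharmonic up to a bounded error, and Lemma 2.1 below gives the stated constant. ∎

With diffusion, these two equations no longer close. Moreover, the diffusive and inviscid propagators stay at distance at least one in operator norm, however small $\kappa$ is.

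Blumenthal, Nisoli and Taylor-Crush [BNT] meet the same obstacle when they discretize transfer operators. They measure the approximation error only from a strong norm to a weak one, and they ask only for weak-norm information about the approximant. Subharmonicity then carries that information from curves to regions.

Our argument resembles this scheme, with the inviscid shear as approximant and Proposition 1.2 as the weak-norm information. Their Householder argument needs an eigenfunction whose strong and weak norms are comparable, and a random solution of (1.1) comes with no such bound. Theorem 2.2 does not need one. It shows that when the mixed-norm error is small and *holomorphic in the frequency*, the error can be absorbed exactly into the coefficients of the $\bar\partial$-system. No ratio of norms then enters.

### 1.2 Discussion of prior work

#### 1.2.1 Mixing and upper bounds

The model (1.3) and its "strange eigenmodes" were introduced numerically in [Pi]. Exponential mixing was proved in [BCG], and decay at a rate independent of $\kappa$ in [CIS]. These works follow the approach of [BBP] for stochastic Navier–Stokes flows. The power spectrum of a forced scalar in (1.3) is studied in [BC].

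#### 1.2.2 Lower bounds

General energy methods give only doubly exponential lower bounds on $\|f_t\|$ [MD]. Superexponential decay does occur for some flows [Ro], and the Lyapunov spectrum of a transfer operator cocycle can collapse to $-\infty$ [GQ].

Hairer, Punshon-Smith, Rosati and Yi [HPRY] proved $\lambda^\kappa\gtrsim-\kappa^{-q}$, for any $q>3$, for the two-dimensional Navier–Stokes equations with nondegenerate noise. Shear flows and rapidly oscillating flows are treated in [AX].

The closest work is that of R. Chemnitz and D. Chemnitz [CC], extended by Stacy [St]. They prove (ii) for a white-in-time analogue of (1.3) and for a three-dimensional version of it. We take from [CC] the idea of following the logarithm of a few low modes. Their proof uses Itô calculus and relies on the velocity being white in time. For (1.3) itself, we know of no earlier proof even that $\lambda^\kappa$ is finite.

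#### 1.2.3 Tools

Bounding Lyapunov exponents by subharmonicity in a phase is due to Herman [He]. Inequalities of the form $|\bar\partial\Psi|\le C|\Psi|$ belong to the theory of Carleman, Bers and Vekua [Ve]. Section 2.2 solves a local inverse spectral problem for a Dirac system. It uses Laplace representations, as in [Si], and linearization by squared solutions, as in [PT]. Section 3 uses Hill determinants and the saddle point method.

### 1.3 Plan for the paper

Section 2 gives the abstract method. Section 3 verifies its hypothesis for one diffusive shear, which is the main analytic step. Section 4 deduces the results for flows, and Section 5 discusses their scope.

## 2. General method for lower bounds

**Notation.** For a continuous vector-valued function $W$ on the circle, put
$$\langle W\rangle=\frac1{2\pi}\int_0^{2\pi}\log|W(\theta)|\,d\theta\in[-\infty,\infty).$$
By Fatou's lemma,
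$$\limsup_n\langle W_n\rangle\le\langle W\rangle\quad\text{if }W_n\to W\text{ uniformly}. \tag{2.1}$$
We write $\mathbf e=(1,0)$, $X(a,b)=(b,a)$ and $(l)_m=l(l+1)\cdots(l+m-1)$. In Sections 2 and 3, the constants $c,C$ depend only on a fixed bound $B$ for the parameters.

### 2.1 A Jensen-type inequality

**Lemma 2.1.** *Let $\Psi$ be a smooth map from the closed unit disk to $\mathbb C^n$. Suppose $|\bar\partial\Psi(z)|\le\omega(|z|)\,|\Psi(z)|$ with $\omega\in L^2(0,1)$. Then*
$$\langle\Psi(e^{i\theta})\rangle\ge\log|\Psi(0)|-2\|\omega\|_{L^1}-\|\omega\|_{L^2}^2 .$$

*Proof.* We may assume that $\Psi$ has no zeros: append a constant component $\delta>0$, and let $\delta\to0$ at the end. Using the Hermitian product, put
$$a=\frac{(\bar\partial\Psi,\Psi)}{|\Psi|^2},\qquad b=\frac{(\partial\Psi,\Psi)}{|\Psi|^2}.$$
Then $|a|\le\omega$ and $\partial\log|\Psi|^2=b+\bar a$. Differentiation and the Cauchy–Schwarz inequality give
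$$\bar\partial b-\partial a=\Big(\frac{|\partial\Psi|^2}{|\Psi|^2}-|b|^2\Big)-\Big(\frac{|\bar\partial\Psi|^2}{|\Psi|^2}-|a|^2\Big)\ge-\omega^2 .$$
Hence $\bar\partial\partial\log|\Psi|^2\ge2\operatorname{Re}\partial a-\omega^2$. By Green's formula,
$$\langle\Psi\rangle-\log|\Psi(0)|\ge\frac1\pi\int_{|z|<1}\big(2\operatorname{Re}\partial a-\omega^2\big)\log\frac1{|z|}\,dA .$$
Integration by parts turns the first term into $\pi^{-1}\operatorname{Re}\int a/z\,dA$, which is at least $-2\|\omega\|_{L^1}$. The second term equals $-2\int_0^1\omega^2r\log(1/r)\,dr$, which is at least $-\|\omega\|^2_{L^2}$. ∎

### 2.2 Stability in a mixed norm

For $|\beta|\le B$, $0\le r\le1$ and $\operatorname{Re}l\ge1/8$, define
$$\varphi_0(r,l)=\sum_{m\ge0}\frac{(-\beta^2r^2)^m}{m!\,(l)_m},\qquad \psi_0(r,l)=\beta r\sum_{m\ge0}\frac{(-\beta^2r^2)^m}{m!\,(l)_{m+1}},$$
and $\mathbf J^\beta(l)=(\varphi_0(1,l),\psi_0(1,l))$. The series show that
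$$|\varphi_0-1|+|\psi_0|\le Cr/|l|. \tag{2.2}$$
For integers $l\ge1$, the vector $\beta^{l-1}\mathbf J^\beta(l)/(l-1)!$ is the pair of Bessel functions $(J_{l-1}(2\beta),J_l(2\beta))$. These are the amplitudes with which the inviscid shear sends mode $l$ to modes $1$ and $0$.

We compare another propagator with the inviscid one by keeping only these two rows and rescaling each column by a scalar. The rescaling plays the role of the strong norm, and the two rows give the weak one. The error is measured by
$$\|F\|_*=\sup_{\operatorname{Re}l>1/4}|l|^{2/3}|F(l)| .$$

**Theorem 2.2.** *There are $\eta,C>0$, depending only on $B$, with the following property. Let $|\beta|\le B$, and let $v^\pm:\{\operatorname{Re}l>1/4\}\to\mathbb C^2$ be holomorphic with $\|v^\pm-\mathbf J^{\pm\beta}\|_*\le\eta$. Put $v_l=v^+(l)$ for $l\ge1$, and $v_l=Xv^-(1-l)$ for $l\le0$. Then every finitely supported sequence $(c_l)$ satisfies*
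$$\Big\langle\sum_lc_lv_le^{il\theta}\Big\rangle\ge\log|(c_0,c_1)|-C .$$

For the proof, we realize the vectors $v_l$ as boundary values of a $\bar\partial$-system with radial coefficients. Given complex-valued $p,q\in L^2(0,1)$, consider
$$\varphi(r)=1+\int_0^rp(s)\psi(s)\,ds,\qquad \psi(r)=\int_0^r(s/r)^{2l-1}q(s)\varphi(s)\,ds. \tag{2.3}$$
Solve this system by iteration, and put $\Phi_{p,q}(l)=(\varphi(1),\psi(1))$. The constant coefficients $(p_0,q_0)=(-2\beta,2\beta)$ give the solution $(\varphi_0,\psi_0)$. Thus $\Phi_{p_0,q_0}=\mathbf J^\beta$ and $\Phi_{q_0,p_0}=\mathbf J^{-\beta}$.

**Lemma 2.3.** *If $\eta$ is small enough and $v^\pm$ are as in Theorem 2.2, there is a pair $(p,q)$ within distance $1$ of $(p_0,q_0)$ in $L^2\times L^2$ such that*
$$\det(v^+,\Phi_{p,q})\equiv0,\qquad\det(v^-,\Phi_{q,p})\equiv0 .$$

#### Proofs

*Proof of Lemma 2.3.* Let $\mathcal H$ be the Hardy space $H^2$ of the half-plane $\operatorname{Re}l>1/4$. By the Paley–Wiener theorem,
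$$\mathcal Mh(l)=\int_0^1h(t)\,t^{2l-1}dt$$
defines an isomorphism $L^2(0,1)\to\mathcal H$. The norm $\|\cdot\|_*$ controls both the norm of $\mathcal H$ and the supremum norm.

*The forward map.* The term of degree $m\ge1$ in the series for $\Phi_{p,q}$ is
$$\int_{0<r_1<\dots<r_m<1}q(r_1)p(r_2)q(r_3)\cdots\Big(\frac{r_1r_3\cdots}{r_2r_4\cdots}\Big)^{2l-1}dr .$$
It contributes to $\psi$ for odd $m$ and to $\varphi$ for even $m$. Fix $r_2,\dots,r_m$, and use the fraction $t\in(0,1)$ as the variable in place of $r_1$. Then $r_1=Rt$ with $R\le1$, and $\|Rq(R\,\cdot)\|_{L^2}\le\|q\|_{L^2}$. By Minkowski's inequality, the term has $\mathcal H$-norm at most
$$C\|q\|_{L^2}\,(\|p\|_{L^1}+\|q\|_{L^1})^{m-1}/(m-1)! .$$
So $(p,q)\mapsto\Phi_{p,q}-\mathbf e$ is a holomorphic map $L^2\times L^2\to\mathcal H\times\mathcal H$ that is bounded on bounded sets. The same is then true of
$$F(p,q)=\big(\det(v^-,\Phi_{q,p}),\ \det(v^+,\Phi_{p,q})\big).$$

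Let $F_0$ denote this map when $v^\pm=\mathbf J^{\pm\beta}$, so that $F_0(p_0,q_0)=0$. By Cauchy's estimates, on the unit ball around $(p_0,q_0)$ we have
$$\|F-F_0\|_{C^1}\le C\eta,\qquad\|D^2F_0\|\le C .$$
By the inverse function theorem, it suffices to show that $DF_0(p_0,q_0)$ has an inverse of norm at most $C$.

*The linearization.* For $\operatorname{Re}l\ge1/2$, (2.3) gives
$$\frac{d}{dr}\Big[r^{2l-1}(\varphi_0\psi-\psi_0\varphi)\Big]=r^{2l-1}\big[(q-q_0)\varphi\varphi_0-(p-p_0)\psi\psi_0\big].$$
Therefore the second component of $DF_0(p_0,q_0)(\dot p,\dot q)$ is
$$\int_0^1r^{2l-1}\big(\dot q\,\varphi_0^2-\dot p\,\psi_0^2\big)\,dr .$$
This formula extends to $\operatorname{Re}l>1/4$ by analyticity. The first component is the same with $\dot p$ and $\dot q$ exchanged.

By (2.2), each of $\varphi_0(r,\cdot)^2-1$ and $\psi_0(r,\cdot)^2$ has the form $\mathcal Mk_r$ with $\|k_r\|_{L^2}\le Cr$. Also
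$$r^{2l-1}\mathcal Mk_r(l)=\int_0^rr^{-1}k_r(s/r)\,s^{2l-1}ds .$$
Hence $DF_0(p_0,q_0)=\mathcal M(I+K)$, where $K$ has a matrix kernel supported in $\{s<r\}$ and $\|K\|_{HS}^2\le C\int_0^1r\,dr$. A Hilbert–Schmidt Volterra operator satisfies $\|K^m\|\le\|K\|_{HS}^m/\sqrt{(m-1)!}$. So $I+K$ has an inverse of norm at most $C$. ∎

*Proof of Theorem 2.2.* For $l\ge1$, set $(U_l,V_l)=r^{l-1}(\varphi,\psi)$ with $\varphi,\psi$ as in (2.3). For $l\le0$, define $(V_l,U_l)$ by the same formula, with $1-l$ in place of $l$ and with $p,q$ exchanged. In both cases,
$$U_l'-\frac{l-1}rU_l=pV_l,\qquad V_l'+\frac lrV_l=qU_l .$$
Given a finitely supported sequence $(b_l)$, put
$$U(re^{i\theta})=\sum b_lU_l(r)e^{i(l-1)\theta},\qquad V(re^{i\theta})=\sum b_lV_l(r)e^{il\theta}.$$
Then
$$\bar\partial U=\tfrac12pV,\qquad\partial V=\tfrac12qU,\qquad(U,V)(0)=(b_1,b_0).$$

If $p,q\in C_c^\infty(0,1)$, then $\Psi=(U,\bar V)$ is smooth. Lemma 2.1 gives
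$$\Big\langle\sum b_l\,(U_l,V_l)(1)\,e^{il\theta}\Big\rangle\ge\log|(b_0,b_1)|-C, \tag{2.4}$$
where $C$ depends only on a bound for the $L^2$ norms of $p$ and $q$. By approximation and (2.1), this holds for all $p,q\in L^2$.

Now take $p,q$ from Lemma 2.3. The vectors $(U_l,V_l)(1)$ are nonzero, by uniqueness for linear differential equations. So $v_l=\gamma_l\,(U_l,V_l)(1)$ for some scalars $\gamma_l$. Since $J_0$ and $J_1$ have no common zero, $|v_0|,|v_1|\ge c$ for small $\eta$. Hence $|\gamma_0|,|\gamma_1|\ge c$. Apply (2.4) with $b_l=\gamma_lc_l$. ∎

## 3. Analytic framework

On $\ell^2(\mathbb Z)$, let
$$(\mathcal Ag)_j=\beta(g_{j+1}-g_{j-1})-\varepsilon(j-\nu)^2g_j,\qquad G=e^{\mathcal A},$$
where $\beta,\nu$ are real and $\varepsilon\ge0$. The operator $G$ is a contraction. For $\varepsilon=0$ we have $G_{jl}=J_{l-j}(2\beta)$.

### 3.1 The inequality for one diffusive shear

**Theorem 3.1.** *For each $B$ there are $\varepsilon_0,C>0$ such that, for $|\beta|,|\nu|\le B$, $0\le\varepsilon\le\varepsilon_0$ and all $g\in\ell^2(\mathbb Z)$,*
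$$\Big\langle\sum_l(G_{1l},G_{0l})\,g_le^{il\theta}\Big\rangle\ge\log|(g_0,g_1)|-C .$$

The hypothesis of Theorem 2.2 is supplied by the following result, proved in Sections 3.2–3.4.

**Proposition 3.2.** *Let $0<|\beta|\le B$, $|\nu|\le B$, and let $\varepsilon>0$ be small in terms of $B$. There are holomorphic functions $\mu$ (scalar) and $v$ ($\mathbb C^2$-valued) on $\operatorname{Re}l>1/8$, and a vector $v_\infty$, such that:*

- *(a) $(G_{1l},G_{0l})=\beta^{l-1}\mu(l)v(l)$ for integers $l\ge1$;*
- *(b) $|v(l)-v_\infty|\le C|l|^{-3/4}$ and $|v_\infty-\mathbf e|\le C\varepsilon$;*
- *(c) as $\varepsilon\to0$, both $\mu-1/\Gamma$ and $v-\mathbf J^\beta$ tend to zero, locally uniformly in $l$ and uniformly in $\beta,\nu$.*

*Proof of Theorem 3.1.* The case $\beta=0$ is trivial, and the case $\varepsilon=0$ is Proposition 1.2. By (2.1), we may assume that $g$ is finitely supported.

The reflection $j\mapsto1-j$ replaces $(\beta,\nu)$ by $(-\beta,1-\nu)$. Apply Proposition 3.2 to both pairs of parameters, and mark the resulting objects by $+$ and $-$. For $l\le0$ we obtain
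$$(G_{1l},G_{0l})=(-\beta)^{-l}\mu^-(1-l)\,Xv^-(1-l).$$
Let $E=I+O(\varepsilon)$ be the matrix with columns $v^+_\infty$ and $Xv^-_\infty$. Put
$$\tilde v^+=E^{-1}v^+,\qquad\tilde v^-=XE^{-1}Xv^- .$$
By (b) and (2.2), $|\tilde v^\pm-\mathbf J^{\pm\beta}|\le C|l|^{-3/4}$. Together with (c), this gives $\|\tilde v^\pm-\mathbf J^{\pm\beta}\|_*\to0$ as $\varepsilon\to0$.

So Theorem 2.2 applies to $E^{-1}\sum_l(G_{1l},G_{0l})g_le^{il\theta}$, with $c_1=\mu^+(1)g_1$ and $c_0=\mu^-(1)g_0$. Since $\mu^\pm(1)\to1$, the result follows. ∎

### 3.2 Continuation to complex frequencies

Write $\lambda=\varepsilon s^2$, $\sigma=\operatorname{Re}s>0$ and $N=\varepsilon\sigma^2$. We always assume $N\ge N_0$, where $N_0$ is large in terms of $B$. Put
$$d(z)=\lambda+\varepsilon(z-\nu)^2=\varepsilon(z-\nu+is)(z-\nu-is).$$
For real $z$ we have $|d(z)|\ge N$. A Neumann series shows that $R=(\lambda-\mathcal A)^{-1}$ exists, and that
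$$d(1)\,(R_{11},R_{01})=\mathbf e+O(1/N). \tag{3.1}$$

Define the Hill determinant
$$Z(z)=\sum_I\prod_{m\in I}h(z+m),\qquad h(z)=\frac{\beta^2}{d(z)d(z+1)} .$$
Here $I$ runs over the finite subsets of $\{1,2,\dots\}$ with no two consecutive elements, including the empty set. Each $d(z+m)$ occurs at most once in each term. Moreover,
$$Z(z-1)=Z(z)+h(z)Z(z+1),\qquad \lim_{m\to\infty}Z(z+m)=1. \tag{3.2}$$

**Lemma 3.3.** *On the strip $|\operatorname{Im}z|\le\sigma/2$, the function $Z$ has no zeros and $|\log Z|\le C\sigma/N^2$. For $|l|\le\sigma/4$,*
$$|\log Z(l)-\log Z(1)|\le C(1+|l|)/N^2 .$$

*Proof.* On the strip, both factors $z-\nu\pm is$ have imaginary part of size at least $\sigma/2$. Hence $|h|\le1/4$, and
$$\sum_m|h(z+m)|\le C\varepsilon^{-2}\sigma^{-3}=C\sigma/N^2 .$$
Downward induction in (3.2) gives $|Z(z-1)/Z(z)-1|\le2|h(z)|$. This proves the first claim, and Cauchy's estimate gives the second. ∎

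For $j\in\{0,1\}$, the bounded sequence $y_l=R_{jl}$ solves
$$d(l)y_l=\beta(y_{l-1}-y_{l+1}),\qquad l\ge2 .$$
A bounded solution is determined by $y_1$, because $|d|>2|\beta|$. By (3.2), $\beta^{l-1}Z(l)/\prod_{m=1}^ld(m)$ is a bounded solution. Consequently
$$(R_{1l},R_{0l})=\beta^{l-1}P(l,s)\,Z(l)\,H(s)\qquad(l\ge1),$$
where
$$P(l,s)=\frac{\varepsilon^{-l}\,\Gamma(1-\nu+is)\,\Gamma(1-\nu-is)}{\Gamma(l+1-\nu+is)\,\Gamma(l+1-\nu-is)},\qquad H(s)=\frac{d(1)\,(R_{11},R_{01})}{Z(1)} .$$
By (3.1), Lemma 3.3 and Cauchy's estimate, for each fixed $c>0$,
$$H=\mathbf e+O(\varepsilon),\qquad H'=O(\varepsilon^2)\qquad\text{on }\operatorname{Re}s\ge c/\varepsilon. \tag{3.3}$$

For complex $l$, define $\mu$ and $\mu v$ by integrating upward along a vertical line in the $s$-plane:
$$\mu(l)=\frac1{2\pi i}\int e^\lambda P\,d\lambda,\qquad \mu(l)v(l)=\frac1{2\pi i}\int e^\lambda P\,Z(l)\,H\,d\lambda. \tag{3.4}$$
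The poles of $Z(l)$ are cancelled by zeros of $P$. For bounded $l$, the integrands have Gaussian decay on vertical strips. So both integrals are entire in $l$ and do not depend on the line.

The image of the line in the $\lambda$-plane is a parabola around the spectrum of $\mathcal A$. The resolvent formula for $e^{\mathcal A}$ therefore gives Proposition 3.2(a). What remains is to show that $\mu$ has no zeros in the half-plane, and to estimate $v$ there.

We use Stirling's formula in two forms, with principal branches. If $z$ is at a large distance $\varrho$ from $(-\infty,0]$, then
$$\Gamma(z+1-\nu)=\sqrt{2\pi}\,z^{z+1/2-\nu}e^{-z}\big(1+O(1/\varrho)\big). \tag{3.5}$$
For every $z$, the reflection formula gives
$$|\Gamma(z+1-\nu)|^{-1}\le C(1+|z|)^{\nu-1/2}\,|z^{-z}e^z|\prod_{m\ge1}\min(1,|z+m-\nu|). \tag{3.6}$$

### 3.3 The saddle point

Put $x=\varepsilon l$ and $w=\varepsilon s$. Where (3.5) applies, $se^\lambda P$ is asymptotic, up to a factor independent of $s$, to
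$$s^{2-2\nu}(l+is)^{\nu-1/2}(l-is)^{\nu-1/2}\,e^{S(w)/\varepsilon}, \tag{3.7}$$
where
$$S(w)=w^2-\pi w-(x+iw)\log(x+iw)-(x-iw)\log(x-iw).$$
The next lemma shows that a single saddle point dominates throughout the closed right half-plane. By conjugation symmetry, it is enough to treat $\operatorname{Im}x\ge0$.

**Lemma 3.4.** *Let $x=x_1+ix_2\ne0$ with $x_1,x_2\ge0$. There is a point $w_*=\alpha+i\tau_*$ with $0\le\tau_*\le\alpha$ and $0<\alpha<\pi/2$ such that the following hold, with absolute constants.*

- *(a) $\alpha^2\asymp\min(|x|,1)$ and $|w_*-\pi/2|\le C/|x|$.*
- *(b) On the disk $|w-w_*|\le c\alpha$, we have $|x\pm iw|\asymp|x|+\alpha$ and $|\arg(x\pm iw)|\le4\pi/5$. Also $|S''|\le C$ and $|S'''|\le C/\alpha$ there.*
- *(c) $S'(w_*)=0$ and $\operatorname{Re}S''(w_*)\ge2$.*
- *(d) $\operatorname{Re}S(\alpha+i\tau)\le\operatorname{Re}S(w_*)-\frac12(\tau-\tau_*)^2$ for all real $\tau$.*

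*Proof.* We solve $w\sin w=x\cos w$ in the strip $0<\operatorname{Re}w<\pi/2$. For any solution, integration by parts shows that $\chi(y)=\cos(wy)$ satisfies
$$w^2\int_0^1|\chi|^2=\int_0^1|\chi'|^2+x\,|\chi(1)|^2 .$$
So every solution in the strip lies in the triangle $0\le\operatorname{Im}w\le\operatorname{Re}w<\pi/2$.

There is no solution on the sides of the strip. Indeed, $w\tan w=-\tau\tanh\tau$ for $w=i\tau$, and $\operatorname{Re}(w\tan w)=-\tau\coth\tau<0$ for $w=\pi/2+i\tau$ with $\tau\ne0$. The point $\pi/2$ is not a solution either. Hence the number of solutions in the strip does not depend on $x$. There is a solution for real $x>0$, so there is a solution $w_*$ for every $x$.

On the triangle, $|w\tan w|\asymp|w|^2/|w-\pi/2|$, which gives (a). Next,
$$x\pm iw_*=\pm iw_*e^{\mp iw_*}/\cos w_* , \tag{3.8}$$
so $|x\pm iw_*|\asymp|x|+\alpha$. Since $0\le\tau_*\le\alpha$, we also have
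$$0<\arg(x+iw_*)\le3\pi/4,\qquad|\arg(x-iw_*)|\le\pi/2. \tag{3.9}$$
The derivatives of $S$ are
$$S'=2w-\pi-i\log(x+iw)+i\log(x-iw),\qquad S''=2+\frac{2x}{x^2+w^2}.$$
Part (b) follows, using Cauchy's estimate for $S'''$. By (3.8), $e^{iS'(w_*)}=1$. By (3.9), $|\operatorname{Re}S'(w_*)|<2\pi$. Thus $S'(w_*)=0$.

On the line $w=\alpha+i\tau$, put $D(\tau)=\log\big(|x-iw|/|x+iw|\big)$. Then
$$\frac d{d\tau}\operatorname{Re}S=-(2\tau+D),\qquad D'=\frac{x_1+\tau}{|x-iw|^2}+\frac{x_1-\tau}{|x+iw|^2}.$$
The function $D$ has the sign of $x_1\tau-x_2\alpha$. So $\mathcal I=\{\tau\ge0:D\le0\}$ is an interval containing $0$. It contains $\tau_*$, because $D(\tau_*)=-2\tau_*$.

On $\mathcal I$ we have $|x-iw|\le|x+iw|$, and therefore $D'\ge0$. Since $\operatorname{Re}S''=2+D'$, this completes (c).

To the right of $\mathcal I$ we have $2\tau+D\ge2(\tau-\tau_*)$. Combining this with $D'\ge0$ on $\mathcal I$ gives
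$$\operatorname{Re}S(w)-\operatorname{Re}S(w_*)\le-(\tau-\tau_*)^2\qquad(\tau\ge0).$$
For $\tau\le0$ we have $D\le0$, so the difference is at most $-\tau_*^2-\tau^2$. This proves (d). ∎

### 3.4 Proof of Proposition 3.2

Take $\operatorname{Re}l\ge1/8$ and $\operatorname{Im}l\ge0$. The constant $l_0$ is chosen in Step 1.

**Step 1: the scalar integral for $|l|\ge l_0$.** Integrate along $s=s_*+it/\sqrt\varepsilon$, where $s_*=w_*/\varepsilon$. On this line,
$$\sigma=\alpha/\varepsilon,\qquad N=\alpha^2/\varepsilon\asymp\min(|l|,1/\varepsilon).$$
Fix $\delta>0$ so small that $\varepsilon|l|\le\delta$ implies $|l|\le\sigma/4$. Let $\rho(t)$ be $se^\lambda P$ divided by its value at $t=0$.

For $|t|\le c\sqrt N$, (3.7) and Lemma 3.4(b) give
$$\rho(t)=e^{(S(w)-S(w_*))/\varepsilon}\Big(1+O\big((1+|t|)/\sqrt N\big)\Big).$$
The exponent equals $-\frac12S''(w_*)t^2+O(|t|^3/\sqrt N)$.

For $|t|\ge c\sqrt N$, use (3.6) for the Gamma factor with $z=l-is$, and (3.5) for the other three. We claim that $|s|$, $|l+is|$ and $1+|l-is|$ each differ from their values at $t=0$ by a factor of at most $Ct^2$. Each of them moves by at most $|t|/\sqrt\varepsilon$. The first two are at least $\sigma\ge\varepsilon^{-1/2}$. The third is at least $\sigma/2$ if $\varepsilon|l|\le\delta$; otherwise $\varepsilon^{-1/2}\le C|t|$. This proves the claim.

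By Lemma 3.4(c) and (d), for $l_0$ large and $\varepsilon$ small we conclude that
$$|\rho(t)|\le Ce^{-t^2/4},\qquad\Big|\int\rho\,dt\Big|\ge c. \tag{3.10}$$
In particular $\mu(l)\ne0$, and
$$v(l)=\frac{\int\rho\,Z(l)H\,dt}{\int\rho\,dt}.$$

**Step 2: the range $|l|\le\delta/\varepsilon$.** If $|l|\ge l_0$, then (3.1) and Lemma 3.3 give $Z(l)H=\mathbf e+O(1/|l|)$ on the whole line. By (3.10),
$$|v(l)-\mathbf e|\le C/|l|. \tag{3.11}$$
If $|l|\le l_0$, use instead the line on which $N=N_0$. There $Z(l)H$ is bounded, and $P=\lambda^{-l}(1+O(\sqrt\varepsilon))$ by (3.5). Hankel's formula gives $\mu(l)=1/\Gamma(l)+O(\sqrt\varepsilon)$. So $\mu(l)\neq0$, and (3.11) holds in this range too.

**Step 3: the range $|l|\ge\delta/\varepsilon$.** Now $\alpha\asymp1$ and $N\asymp1/\varepsilon$. For $|t|\le c\sqrt N$, Lemma 3.4(b) gives $|d(l+m)|\ge c\varepsilon(|l|+m)^2$ for all $m\ge1$. Hence
$$Z(l)=1+O(\varepsilon^{-2}|l|^{-3})=1+O(1/|l|).$$

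For every $t$ we have $|d(l+m)|\ge\alpha|z+m-\nu|$, where $z=l-is$. Each $d(l+m)$ occurs at most once in each term of $Z(l)$, so
$$|Z(l)|\prod_{m\ge1}\min(1,|z+m-\nu|)\le\exp\Big(C\sum_{m\ge1}\max(1,|z+m-\nu|)^{-2}\Big)\le C .$$
The product on the left also appears in (3.6). So the argument of Step 1 gives $|\rho Z(l)|\le Ce^{-t^2/4}$ for all $t$.

Put $s_\infty=\pi/(2\varepsilon)$. By (3.3) and Lemma 3.4(a),
$$|H(s)-H(s_\infty)|\le C\varepsilon^2|s-s_\infty|\le C\big(|l|^{-1}+\varepsilon^{3/2}|t|\big).$$
These estimates and (3.10) give
$$|v(l)-H(s_\infty)|\le C\big(|l|^{-1}+\varepsilon^{3/2}\big). \tag{3.12}$$

**Step 4: the limit at infinity.** Integrate along $s=s_\infty+it/\sqrt\varepsilon$. Let $\rho_\infty(t)$ be $se^\lambda\Gamma(1-\nu+is)\Gamma(1-\nu-is)$ divided by its value at $t=0$. By (3.5),
$$\rho_\infty(t)=e^{-t^2}(s/s_\infty)^{2-2\nu}\big(1+O(\varepsilon)\big).$$
Define $v_\infty=\int\rho_\infty H\,dt\big/\int\rho_\infty\,dt$. By (3.3),
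$$|H(s)-v_\infty|\le C\varepsilon^{3/2}(1+|t|),\qquad|v_\infty-\mathbf e|\le C\varepsilon. \tag{3.13}$$

Suppose $|l|\ge L\varepsilon^{-2}$, where $L$ is a large constant. Up to a factor independent of $t$, we have $se^\lambda P=\rho_\infty Q$, where
$$Q=\prod_{m\ge1}\Big(1+\frac{s^2}{(l+m-\nu)^2}\Big)=\prod_{m\ge1}\frac{d(l+m)}{\varepsilon(l+m-\nu)^2}.$$
Here $\sum_m|l+m-\nu|^{-2}\le C/|l|$ and $|s|^2\le C\varepsilon^{-2}(1+\varepsilon t^2)$. The denominators in $Z(l)$ cancel against factors of $Q$. Therefore
$$|Q-1|\le C\varepsilon^{-2}|l|^{-1}e^{t^2/8},\qquad|Q\,(Z(l)-1)|\le C\varepsilon^{-2}|l|^{-3}e^{t^2/8}.$$
For $L$ large, $|\int\rho_\infty Q|\ge c$. Since $\int\rho_\infty(H-v_\infty)=0$, we have
$$(v(l)-v_\infty)\int\rho_\infty Q=\int\rho_\infty(Q-1)(H-v_\infty)+\int\rho_\infty Q\,(Z(l)-1)H .$$
It follows that
$$|v(l)-v_\infty|\le C\varepsilon^{-1/2}|l|^{-1}\le C|l|^{-3/4}.$$
For $|l|\le L\varepsilon^{-2}$, the bound $C|l|^{-3/4}$ follows from (3.11)–(3.13). This proves (b).

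**Step 5: the inviscid limit.** The assertion about $\mu$ in (c) was shown in Step 2, whose argument applies on any compact set.

Fix an integer $l\ge1$, and expand $G_{jl}$ in its Dyson series in $\beta$. The $m$-th term vanishes for $m<l-j$ and is bounded by $|2\beta|^m/m!$. Its coefficient converges as $\varepsilon\to0$, uniformly in $\nu$. Hence
$$\beta^{1-l}\big(G_{jl}-J_{l-j}(2\beta)\big)\to0\qquad(j=0,1),$$
uniformly in $\beta$ and $\nu$. By (a), $v(l)-\mathbf J^\beta(l)\to0$.

By (b) and (2.2), the functions $v-\mathbf J^\beta$ are uniformly bounded on the half-plane. Any locally uniform limit of them as $\varepsilon\to0$ vanishes at all positive integers. These points violate the Blaschke condition, so the limit is zero. Montel's theorem now gives (c). ∎

## 4. Results for explicit flows

### 4.1 Plane waves with random phases

Let $d\ge2$, let $A>0$, and let $\Xi\subset\mathbb Z^d\setminus\{0\}$ be finite. Consider
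$$u(t,x)=\operatorname{Re}\big(a_ne^{i(\xi_n\cdot x-\theta_n)}\big),\qquad t\in[n,n+1), \tag{4.1}$$
where $\xi_n\in\Xi$, and $a_n\in\mathbb C^d$ satisfies $|a_n|\le A$ and $a_n\cdot\xi_n=0$.

We assume that there is a filtration $(\mathcal F_n)$ for which $a_n$ and $\xi_n$ are $\mathcal F_n$-measurable. The phase $\theta_n$ is assumed to be $\mathcal F_{n+1}$-measurable, uniform, and independent of $\mathcal F_n$. This class contains (1.3), its analogues in higher dimensions, and flows that alternate the three helical waves of an ABC field.

**Theorem 4.1.** *Let $k_0\in\mathbb Z^d\setminus\{0\}$, and put*
$$\Lambda=\Big\{k_0+\sum_{\xi\in\Xi'}\xi:\ \Xi'\subset\Xi\Big\},\qquad M_n=\max_{k\in\Lambda}|\hat f_n(k)| .$$
*There are $C,\kappa_0>0$, depending only on $A$, $\Xi$ and $k_0$, such that the following holds. If $0\le\kappa\le\kappa_0$ and $f_0\in L^2$ has $\hat f_0(k_0)\ne0$, then the solution of (1.1), (4.1) satisfies*
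$$\mathbb E[\log M_{n+1}\mid\mathcal F_n]\ge\log M_n-C\quad\text{for all }n. \tag{4.2}$$
*Consequently $\mathbb E\log\|f_n\|\ge\log|\hat f_0(k_0)|-Cn$, and*
$$\limsup_{n\to\infty}\frac1n\log M_n\ge-C\quad\text{almost surely}.$$

*Proof.* Condition on $\mathcal F_n$, and write $\xi=\xi_n$ and $a=a_n$. Every point of $\Lambda$ belongs to a pair $\{k,k+\xi\}\subset\Lambda$. Choose such a pair containing a point where $M_n$ is attained.

The coefficients $g_j(t)=\hat f_{n+t}(k+j\xi)$ satisfy a closed system. Since $a\cdot\xi=0$, it has the form
$$\dot g_j=\beta\big(e^{i\theta}g_{j+1}-e^{-i\theta}g_{j-1}\big)-\kappa|k+j\xi|^2g_j,\qquad\beta=\tfrac12|a\cdot k| .$$
Here $\theta$ differs from $\theta_n$ by an $\mathcal F_n$-measurable constant, so it is conditionally uniform.

Write $|k+j\xi|^2=|\xi|^2(j-\nu)^2+|k^\perp|^2$, where $\nu=-k\cdot\xi/|\xi|^2$, and put $\varepsilon=\kappa|\xi|^2$. Passing to the variables $e^{ij\theta}g_j$ gives
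$$|g_j(1)|=e^{-\kappa|k^\perp|^2}\Big|\sum_lG_{jl}\,g_l(0)\,e^{il\theta}\Big| .$$
The parameters $\beta$, $\nu$ and $|k^\perp|$ are bounded in terms of $A$, $\Xi$ and $k_0$. Since $\sqrt2M_{n+1}\ge|(g_0(1),g_1(1))|$, Theorem 3.1 gives (4.2).

The bound in expectation follows because $M_n\le\|f_n\|\le\|f_0\|$. Finally, let
$$Y=\liminf_{n\to\infty}\frac1n\log\frac{\|f_0\|}{M_n}\ge0 .$$
By (4.2) and the conditional Fatou lemma, $\mathbb E[Y\mid\mathcal F_m]\le C$ for every $m$. Letting $m\to\infty$, martingale convergence gives $Y\le C$ almost surely. ∎

**Remark 4.2.** For every $s$ we have $\|f_n\|_{H^{-s}}\ge c_sM_n$. The case $\kappa=0$ thus shows that the exponential mixing rate of these flows in $H^{-s}$ stays bounded as $s\to\infty$. This question is raised in [CC, Section 1.2], and is answered there for the white-in-time model.

### 4.2 The Pierrehumbert flow

We use two known results.

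- By Ruelle's multiplicative ergodic theorem [Ru], for an i.i.d. sequence of compact contractions $T_n$ of a Hilbert space, almost surely $\lim n^{-1}\log\|T_n\cdots T_1f\|$ exists in $[-\infty,0]$ for every $f$.
- By [CIS, Theorem 1.1 and its corollary for alternating shears], there is $\gamma>0$ such that, for (1.3) and all small $\kappa>0$, we have $\|f_t\|\le K_\kappa e^{-\gamma t}\|f_0\|$ for all mean-zero $f_0$. Here $K_\kappa$ is an almost surely finite random variable. (Their torus has side one, which only rescales $A$ and $\kappa$.)

*Proof of Theorem 1.1.* Apply Theorem 4.1 with $\Xi=\{(1,0),(0,1)\}$. It gives $\limsup n^{-1}\log\|f_n\|\ge-C$ almost surely. The solution operators over the intervals $[2n,2n+2]$ are i.i.d. compact contractions, and $\|f_t\|$ is monotone. So the limit in $t$ exists, and it is at most $\lambda^\kappa$. The second result above gives $\lambda^\kappa\le-\gamma$. Integrating (1.2) gives the bounds on the time average. ∎

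## 5. Comparisons and outlook

### 5.1 Mixed norms without a ratio of norms

In [BNT], the mixed-norm error is multiplied by the ratio of the strong and weak norms of an eigenfunction. A direct perturbation of Proposition 1.2 would have the same form. It would fail whenever the low modes are much smaller than the rest of the scalar. Theorem 2.2 avoids this at the cost of requiring control on a half-plane of frequencies, and Lemma 3.4 is what provides that control for the heat equation.

### 5.2 Other shear profiles

Proposition 1.2 extends to any real trigonometric polynomial profile of degree $r$, with the $2r$ modes $g_{1-r},\dots,g_r$ in place of $g_0,g_1$. Multiply the $m$-th harmonic of the profile by $z^m$ for $m>0$, and by $\bar z^{|m|}$ for $m<0$. Lemma 2.1 then applies to $(g_{1-r},\dots,g_0,\overline{g_1},\dots,\overline{g_r})$. We have not proved the corresponding statement with diffusion, where several saddle points would have to be followed at once.

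### 5.3 Some questions left open

- (a) The constants in Theorem 1.1 depend on one nonzero Fourier mode of the datum. This does not affect the statement about $\lambda^\kappa$, but we expect them to be independent of the datum.
- (b) We do not determine how $\lambda^\kappa$ depends on the amplitude.
- (c) Our argument uses the uniform law of the phases, and it does not cover other laws.
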